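\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbf{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\curl}{\operatorname{curl}}

\title[Necessity of the null condition for variational wave systems]{A note on the necessity of the null condition for variational systems of quasilinear wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Euler--Lagrange system of a Lagrangian
$L(\partial u)=\frac12(|u_t|^2-|\nabla u|^2)+O(|\partial u|^3)$,
where $u$ has an arbitrary number of components.
We prove that in three space dimensions the null condition is necessary, as well as sufficient, for small data to generate small global solutions. If it fails, the lifespan satisfies $\log T_\ep\sim\ep^{-1}$ for an open set of data. In two dimensions, $T_\ep\sim\ep^{-2}$. For uniformly hyperbolic systems the solution is not assumed to stay small, so a singularity forms. The proof is a test function argument. It also gives breakdown in four dimensions for data that are small in every Sobolev space, and for Maxwell's equations in optically isotropic media with a quadratic response.
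\end{abstract}

\maketitle

\section{Introduction}

We consider the system of quasilinear wave equations
\begin{equation}\label{EL}
\sum_{\nu=0}^n\partial_\nu\bigl(L_{P_\nu}(\partial u)\bigr)=0,
\quad (t,x)\in[0,\infty)\times\R^n,
\end{equation}
with the data
\begin{equation}\label{data}
(u,u_t)(0,x)=\ep(f,g)(x),\quad x\in\R^n.
\end{equation}
Here $n\ge2$, $u$ takes values in $\R^N$ with any $N\ge1$, $f,g\in C_0^\infty(\R^n)$, and $\ep>0$ is small. We write $\partial_0=\partial_t$ and $\partial u=(\partial_0u,\dots,\partial_nu)$. The Lagrangian is a smooth function of $P=(P_0,\dots,P_n)\in(\R^N)^{1+n}$ with
\begin{equation}\label{Lag}
L(P)=\frac12\Bigl(|P_0|^2-\sum_{j=1}^n|P_j|^2\Bigr)+L_3(P)+O(|P|^4)
\quad (P\to0),
\end{equation}
where $L_3$ is a cubic form. Thus \eqref{EL} is a quadratic perturbation of $\square u=0$ in which all components may be coupled in the principal part. By polarization, the null condition for \eqref{EL} reads
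\begin{equation}\label{null}
L_3(-a,\omega_1a,\dots,\omega_na)=0
\quad\text{for all } a\in\R^N,\ \omega\in S^{n-1}.
\end{equation}

The purpose of this note is to show that small solutions break down whenever \eqref{null} fails and $n=2,3$, and to find the order of their lifespan.

Let us review what is known. For general quadratic nonlinearities, John and Klainerman \cite{JK} and Klainerman \cite{K85} proved that small solutions exist up to a time of order $\ep^{-2}$ if $n=2$, up to $e^{c/\ep}$ if $n=3$, and globally if $n\ge4$. Christodoulou \cite{C86} and Klainerman \cite{K86} showed that the null condition gives global existence for $n=3$.

For a single equation the converse is well understood. John \cite{J81} gave the first examples. Alinhac \cite{A99} proved blow-up for nondegenerate small data when the null condition fails. Christodoulou \cite{C07} and Speck \cite{Sp16} described the resulting shock in detail. Recently Klainerman, Wang, Yang and Yu \cite{KWYY} proved blow-up for three-dimensional irrotational compressible flow with no nondegeneracy condition on the small data. These proofs follow the characteristics of one scalar wave operator.

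For systems the converse is false in general. The system $\square u=0$, $\square v=u_tv_{tt}$ violates the null condition, yet its small solutions are global. Less trivial examples led to the weak null condition of Lindblad and Rodnianski \cite{LR}. The system just written has no Lagrangian of the form \eqref{Lag}, and one may ask whether the converse holds for systems that have one. To our knowledge this question has been open for $N\ge2$.

The closest results on blow-up for systems are the following. John \cite{J84} treated radial elastic waves, which obey a scalar equation. Speck \cite{Sp18} treated nearly planar solutions of two-dimensional systems with two strictly different speeds, where the principal part of the equation for the singular unknown depends on that unknown only. He pointed out that fully coupled principal parts call for new ideas. An, Chen and Yin \cite{ACY} handled the non-strictly hyperbolic equations of magnetohydrodynamics under planar symmetry.

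A second line of work starts with Sideris \cite{Si85}, who combined finite speed of propagation with weighted averages of the solution. Jin and Zhou \cite{JZ} and Cai and Lai \cite{CL} applied test functions of this kind to particular models of elasticity and magnetohydrodynamics. These arguments need the tested nonlinear term to have a sign.

Neither approach fits \eqref{EL}. The $N$ outgoing speeds coincide at $\partial u=0$, and in general they split and cross conically nearby. So there is no smooth diagonalization, and no single smooth eikonal function to follow. The tested nonlinear terms are in general indefinite, whatever weight is used. We shall get around both difficulties by a relative energy argument whose test function, as in Ikeda and Wakasugi \cite{IW}, is adapted to the adjoint linear operator.

\section{Main Result}

We first fix the set of states in which the equation is considered. Define the Legendre map $\Lambda$ and the energy density $\eta$ by
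$$
\Lambda(P)=(L_{P_0}(P),P_1,\dots,P_n),\qquad
\eta(\Lambda(P))=P_0\cdot L_{P_0}(P)-L(P).
$$
We call an open neighborhood $\mathcal O$ of $P=0$ \emph{admissible} if $\Lambda$ is a diffeomorphism of $\mathcal O$ onto an open set $\mathcal U$ and
\begin{equation}\label{coer}
\min\{|U|,|U|^2\}+|\eta'(U)-U|\le C\eta(U)\quad (U\in\mathcal U),
\end{equation}
where $\eta'$ is the gradient of $\eta$. Note that $\eta(U)=\frac12|U|^2+O(|U|^3)$. There are two basic cases.

\begin{itemize}
\item[(i)] For every $L$, each sufficiently small ball is admissible.
\item[(ii)] The whole space is admissible if $\Lambda$ is a diffeomorphism of it onto itself, $\eta$ is convex, and $|\eta'|\le C(1+\eta)$. Indeed, convexity gives $\eta(U)\ge c|U|$ away from the origin.
\end{itemize}
Case (ii) contains the \emph{uniformly hyperbolic} Lagrangians. By this we mean that $L$ has bounded second derivatives, is uniformly convex in $P_0$, and is uniformly concave in $P'=(P_1,\dots,P_n)$. It also contains
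$L=\frac12(|P_0|^2-|P'|^2)+L_3(P')-c|P'|^4$
for any cubic form $L_3(P')$ and all large $c$.

Fix an admissible $\mathcal O$. By a \emph{solution on $[0,T)$} we mean a function $u\in C^1([0,T)\times\R^n)$ such that $\partial u$ takes values in $\mathcal O$, \eqref{data} holds, and \eqref{EL} and the energy inequality
\begin{equation}\label{enineq}
\partial_t\,\eta(\Lambda(\partial u))+\sum_{j=1}^n\partial_j\bigl(u_t\cdot L_{P_j}(\partial u)\bigr)\le0
\end{equation}
hold in the sense of distributions. A $C^2$ solution of \eqref{EL} satisfies \eqref{enineq} with equality. We put
$$
T_\ep:=\sup\{T>0\,;\ \text{there is a solution on }[0,T)\}.
$$
An upper bound for $T_\ep$ therefore bounds the lifespan of the smooth solution as well.

The known lower bounds are as follows.

\begin{proposition}\label{lower}
Let $f,g\in C_0^\infty(\R^n)$. There is $c>0$ such that, for all small $\ep>0$,
$$
T_\ep\ge c\ep^{-2}\quad(n=2),\qquad T_\ep\ge e^{c/\ep}\quad(n=3).
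$$
If $n\ge4$, or if $n=3$ and \eqref{null} holds, then $T_\ep=\infty$ for all small $\ep>0$.
\end{proposition}

See \cite{JK,K85,C86,K86}, and \cite{Ka,ST} for systems with a symmetric principal part. The symmetry holds here because the coefficients of \eqref{EL} are second derivatives of $L$. The solutions obtained there are smooth, and $\partial u=O(\ep)$.

Our main result is the matching upper bound.

\begin{theorem}\label{main}
Let $n=2$ or $3$, let $\mathcal O$ be admissible, and suppose that \eqref{null} fails. Then there exist $R,\kappa,C>0$ and $f_0,g_0\in C_0^\infty(B_R)$ with the following property. If $f,g\in C_0^\infty(B_R)$ satisfy
\begin{equation}\label{ball}
\|\nabla(f-f_0)\|_{L^2}+\|g-g_0\|_{L^2}<\kappa,
\end{equation}
then
$$
T_\ep\le\begin{cases}
C\ep^{-2}&\text{if}\quad n=2,\\
e^{C/\ep}&\text{if}\quad n=3,
\end{cases}
$$
whenever $0<\ep(1+\|\nabla f\|_{L^\infty}+\|g\|_{L^\infty})\le\kappa$.
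\end{theorem}

Together with Proposition \ref{lower}, this answers the question of Section 1.

\begin{corollary}
Let $n=3$ and let $\mathcal O$ be admissible. The following are equivalent.
\begin{itemize}
\item[(a)] The null condition \eqref{null} holds.
\item[(b)] For all $f,g\in C_0^\infty(\R^3)$, we have $T_\ep=\infty$ for small $\ep$.
\item[(c)] For all $f,g\in C_0^\infty(\R^3)$, we have $\limsup_{\ep\to0}\ep\log T_\ep=\infty$.
\end{itemize}
\end{corollary}

If the support of the data may grow as $\ep\to0$, breakdown comes earlier, and it also occurs in four dimensions.

\begin{theorem}\label{sob}
Let $2\le n\le4$, let $\mathcal O$ be admissible, and suppose that \eqref{null} fails. For small $\ep>0$ there are $f_\ep,g_\ep\in C_0^\infty(\R^n)$ such that
$$
\sup_\ep\bigl(\|f_\ep\|_{H^s}+\|g_\ep\|_{H^s}\bigr)<\infty\quad\text{for every }s\ge0,
$$
and the lifespan for the data $\ep(f_\ep,g_\ep)$ is at most $C\ep^{-4/(5-n)}$.
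\end{theorem}

Thus Klainerman's global existence theorem for $n=4$ has no analogue in unweighted Sobolev spaces when \eqref{null} fails.

The same proof applies to Maxwell's equations in a nonlinear medium,
\begin{equation}\label{Max}
\partial_t\mathbf D-\curl\eta_{\mathbf B}(\mathbf D,\mathbf B)=0,\qquad
\partial_t\mathbf B+\curl\eta_{\mathbf D}(\mathbf D,\mathbf B)=0
\quad\text{in }\R^3.
\end{equation}
We assume that the linear response is isotropic. That is, for $U=(\mathbf D,\mathbf B)$ we have $\eta(U)=\frac12|U|^2+\eta_3(U)+O(|U|^4)$ with a cubic form $\eta_3$. The speed of light is then a double characteristic at $U=0$.

\begin{theorem}\label{maxwell}
Let $\eta$ be smooth and satisfy \eqref{coer} on an open set $\mathcal U\ni0$. Suppose that $\eta_3(\mathbf d,\mathbf b)\ne0$ for some orthogonal vectors $\mathbf d,\mathbf b$ of equal length. Then there are divergence free fields $\mathbf D_0,\mathbf B_0\in C_0^\infty(\R^3)$ and $C>0$ with the following property. For small $\ep>0$, any $C^1$ solution of \eqref{Max} on $[0,T)$ with values in $\mathcal U$ and data $\ep(\mathbf D_0,\mathbf B_0)$ satisfies $T\le e^{C/\ep}$.
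\end{theorem}

\begin{remark}
When \eqref{null} fails, the bounds for \eqref{EL} are collected below.
\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|l|c|c|c|}\hline
&$n=2$&$n=3$&$n=4$\\ \hline
lower bound, any fixed data&$c\ep^{-2}$&$e^{c/\ep}$&$\infty$\\ \hline
upper bound, data as in \eqref{ball}&$C\ep^{-2}$&$e^{C/\ep}$&--\\ \hline
upper bound, data of Theorem \ref{sob}&$C\ep^{-4/3}$&$C\ep^{-2}$&$C\ep^{-4}$\\ \hline
\end{tabular}
\end{center}
We do not claim that the last row is optimal.
\end{remark}

\begin{remark}
In case (ii) the solution may have any size, so Theorem \ref{main} proves that a singularity forms. Moreover, the solution cannot be continued beyond $T_\ep$ even as a $C^1$ weak solution obeying \eqref{enineq}.

In case (i), where nothing is assumed about $L$ away from the origin, the conclusion is weaker. By the continuation criterion \cite{Ma}, either the second derivatives of the smooth solution blow up, or $\partial u$ approaches the boundary of a fixed ball. We do not exclude the second alternative. If it occurs, the energy bound $\|\partial u\|_{L^2}\le C\ep$ forces $\sup|\partial^2u|\ge c\ep^{-2/n}$.
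\end{remark}

\begin{remark}
The set of data \eqref{ball} is open in the energy norm, and no second derivative of the data enters the theorem. On the other hand, we do not treat all data, and we do not describe the singularity. For $N=1$ the works \cite{A99,C07,Sp16,KWYY} give much more in these two respects. For $n=2$ we say nothing about the cubic null condition.
\end{remark}

\begin{remark}
If $\eta_3$ depends on $\mathbf D$ only, the hypothesis of Theorem \ref{maxwell} means simply that $\eta_3\not\equiv0$. An example with the symmetry of a zincblende crystal is
$$
\eta=\tfrac12(|\mathbf D|^2+|\mathbf B|^2)+\gamma D_1D_2D_3+c|\mathbf D|^4,\qquad c\ge\gamma^2>0.
$$
This function is convex, and one can take $\mathcal U=\R^6$.
\end{remark}

The proof takes its use of the adjoint operator from the scheme that Ikeda and Wakasugi \cite{IW} used for the semilinear damped wave equation, building on Zhang \cite{Z}, Kuiper \cite{Ku} and Lin, Nishihara and Zhai \cite{LNZ}. There one puts the equation in divergence form, pairs it with a test function adapted to the adjoint linear operator, and removes the unknown by Young's inequality. Since the contribution of the data is kept, one obtains an explicit relation between $\ep$, the time and the scales of the test function.

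In \cite{IW}, Young's inequality is applied against the positive term $|u|^p$. Here there is no such term. We apply it against the energy instead, and we choose data for which it is almost an equality. The gap in the inequality is a relative energy in the sense of Dafermos \cite{Da} and DiPerna \cite{Di}. While the gap is small, the nonlinear term can be computed from the test function alone. As in \cite{J81,Si85}, the solution is confined to the light cone. The new point is to use a test function that does not vanish on the cone. This produces a boundary term of a definite sign, which closes the gap in finite time.

We use the following notation. The open ball of radius $R$ about the origin of $\R^n$ is $B_R$, and $k=(n-1)/2$. For $x\ne0$ we write $\omega=x/|x|$. Positive constants $C$ and $c$ may differ at each occurrence.

\section{Proof of Theorem \ref{main}}

We begin by writing \eqref{EL} as a first order system in divergence form. Put $U=\Lambda(\partial u)=(\pi,G_1,\dots,G_n)$. The definition of $\eta$ gives $\eta_\pi=P_0$ and $\eta_{G_j}=-L_{P_j}$. Hence \eqref{EL}, the identities $\partial_t\partial_ju=\partial_j\partial_tu$, and \eqref{enineq} become
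\begin{gather}
\partial_tU+A(\partial)\eta'(U)=0,\label{sys}\\
\partial_t\eta(U)+\sum_{j=1}^n\partial_jQ_j(U)\le0,\qquad
Q_j=\tfrac12\,\eta'\cdot A_j\eta'.\label{ent}
\end{gather}
Here $A(\partial)=\sum_{j=1}^nA_j\partial_j$, and $A(\xi)=\sum_{j=1}^n\xi_jA_j$ is given by
\begin{equation}\label{Awave}
A(\xi)(\pi,G_1,\dots,G_n)=-\Bigl(\sum_j\xi_jG_j,\ \xi_1\pi,\dots,\xi_n\pi\Bigr).
\end{equation}
Since $\pi-P_0=O(|P|^2)$, we have
$$
\eta=\tfrac12|U|^2-\tfrac12|\pi-P_0|^2-L_3(P)+O(|P|^4)
=\tfrac12|U|^2-L_3(U)+O(|U|^4).
$$
For $|\omega|=1$, the eigenspace of $A(\omega)$ for the eigenvalue $1$ consists of the vectors $(-a,\omega_1a,\dots,\omega_na)$. So, if \eqref{null} fails, the following three properties hold with $\eta_3=-L_3$.

\begin{itemize}
\item[(A)] The matrices $A_j$ are real and symmetric, and $A(\xi)^3=|\xi|^2A(\xi)$.
\item[(B)] The function $\eta$ is smooth and satisfies \eqref{coer} on an open set $\mathcal U\ni0$, and $\eta=\frac12|U|^2+\eta_3(U)+O(|U|^4)$ with a cubic form $\eta_3$.
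\item[(C)] There are $\omega_0\in S^{n-1}$ and a vector $e_0$ with $A(\omega_0)e_0=e_0$ and $\eta_3(e_0)>0$.
\end{itemize}
The sign in (C) is arranged by replacing $e_0$ with $-e_0$ if necessary. All three theorems will follow from the next estimate, which uses only (A)--(C).

\begin{proposition}\label{key}
Assume {\rm(A)--(C)}. There are constants $\alpha_0,\kappa_0\in(0,1)$, $R_0\ge2$ and $C_0>0$, and for each $\alpha\in(0,\alpha_0]$ a vector valued function
$$
\Phi_\alpha\in C_0^\infty(B_R),\qquad R:=R_0\alpha^{-2},
$$
such that $\sup_\alpha\|\Phi_\alpha\|_{H^s}<\infty$ for every $s$ and the following holds. Let $0<\ep\le\kappa_0$. Let $U:[0,T)\times\R^n\to\mathcal U$ be continuous and satisfy \eqref{sys} and \eqref{ent} in the sense of distributions. Suppose that
\begin{equation}\label{hyp}
\supp U(0)\subset\overline{B_R},\quad
\|U(0)\|_{L^\infty}\le\kappa_0,\quad
\|U(0)-\ep A(\partial)\Phi_\alpha\|_{L^2}\le\kappa_0\ep.
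\end{equation}
Then
\begin{equation}\label{concl}
\ep\int_0^T\bigl(\alpha(t+R)\bigr)^{-k}\,dt\le C_0.
\end{equation}
\end{proposition}

We prepare three lemmas. The first is the usual finite speed of propagation. We include its proof because $U$ is only continuous and may be large.

\begin{lemma}\label{cone}
Let $U$ be a continuous solution of \eqref{sys} and \eqref{ent} with $\supp U(0)\subset\overline{B_R}$. Then $U(t)$ is supported in
$\Omega(t):=\{|x|\le t+R\}$,
and $E(t):=\int\eta(U(t))\,dx$ is nonincreasing.
\end{lemma}

\begin{proof}
Let $h\ge0$ be a Lipschitz function with bounded support. By mollification and the continuity of $U$, \eqref{ent} implies
\begin{equation}\label{loc}
\Bigl[\int h\,\eta(U)\,dx\Bigr]_{t_1}^{t_2}
\le\int_{t_1}^{t_2}\!\!\int\bigl(h_t\,\eta(U)+\nabla h\cdot Q(U)\bigr)\,dxdt
\end{equation}
for $0\le t_1\le t_2<T$. By (A) we have $\|A(\xi)\|\le|\xi|$. Hence, for small $U$,
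$$
|Q(U)|\le\tfrac12|\eta'(U)|^2\le(1+C|U|)\,\eta(U).
$$

Let $0<t_0<T$ and $|x_0|>t_0+R$. Choose $\sigma>0$ with $(1+\sigma)(t_0+\sigma)<|x_0|-R$, and put
$$
h=\bigl((1+\sigma)(t_0+\sigma-t)-|x-x_0|\bigr)_+,\qquad
\Gamma=\{h>0,\ 0\le t\le t_0\}.
$$
Then $U=0$ on $\Gamma\cap\{t=0\}$. Let $\tau\in[0,t_0]$ be maximal such that $U=0$ on $\Gamma\cap\{t\le\tau\}$, and suppose that $\tau<t_0$. The sections of $\Gamma$ shrink as $t$ grows, and $U$ is uniformly continuous on $\Gamma$. So there is $\tau'\in(\tau,t_0]$ such that $|Q(U)|\le(1+\sigma)\eta(U)$ on $\Gamma\cap\{t\le\tau'\}$. There the integrand on the right of \eqref{loc} is nonpositive. Since $\eta>0$ away from the origin, $U=0$ on $\Gamma\cap\{t\le\tau'\}$. This contradicts the choice of $\tau$. Hence $\tau=t_0$ and $U(t_0,x_0)=0$.

The monotonicity of $E$ follows from \eqref{loc} with $h=1$ on the support of $U$.
\end{proof}

The second lemma is Young's inequality for $\eta$, with a remainder that controls the nonlinearity
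$$
\mathcal N(U):=\eta'(U)-U.
$$

\begin{lemma}\label{young}
There are $\delta,\delta_1,C_1>0$ such that the function
$$
d(U,z):=\eta(U)-z\cdot U+\tfrac12|z|^2+(4C_1+1)|z|^3
$$
has the following properties for $U\in\mathcal U$ and $|z|\le\delta_1$:
\begin{gather}
d(U,z)\ge0,\qquad
|\mathcal N(U)-\eta_3'(z)|\le C\bigl(d(U,z)+|z|\,d(U,z)^{1/2}\bigr),\label{d1}\\
d(U,z)\le|U-z|^2+C|z|^3\quad\text{if }|U|\le\delta.\label{d2}
\end{gather}
\end{lemma}

\begin{proof}
Choose $C_1$ and $\delta$ so that $32C_1\delta\le1$, the ball $|U|\le\delta$ lies in $\mathcal U$, and $|\eta(U)-\frac12|U|^2|\le C_1|U|^3$ on this ball. If $|U|,|z|\le\delta$, then
$$
C_1|U|^3\le4C_1|z|^3+4C_1|U-z|^3\le4C_1|z|^3+\tfrac14|U-z|^2.
$$
It follows that
$$
\tfrac14|U-z|^2+|z|^3\le d(U,z)\le|U-z|^2+(8C_1+1)|z|^3.
$$
Since $\eta_3'$ is quadratic, we also have
$$
|\mathcal N(U)-\eta_3'(z)|\le C|U|^3+C|U-z|\bigl(|U-z|+|z|\bigr).
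$$
These inequalities prove the lemma for $|U|\le\delta$.

If $|U|\ge\delta$, then \eqref{coer} gives $\eta(U)\ge c|U|\ge c\delta$. Take $\delta_1=\min\{\delta,c/2\}$. Then $d(U,z)\ge\eta(U)/2$, and \eqref{coer} gives
$|\mathcal N(U)|+|\eta_3'(z)|\le C\eta(U)\le Cd(U,z)$.
\end{proof}

We now construct the test function. By (A), the matrix $\frac12(A(\omega)^2+A(\omega))$ is the orthogonal projection onto the kernel of $A(\omega)-I$. Put
$$
e(\omega):=\tfrac12\bigl(A(\omega)^2+A(\omega)\bigr)e_0.
$$
Then $A(\omega)e(\omega)=e(\omega)$ and $e(\omega_0)=e_0$. Fix $\alpha_0\in(0,1)$ such that
$$
\eta_3(e(\omega))\ge\tfrac12\eta_3(e_0)\quad\text{for }|\omega-\omega_0|\le\alpha_0.
$$
Fix $\chi\in C_0^\infty(B_1)$ with $\chi\ge0$ and $\chi=1$ on $B_{1/2}$. Fix also $V\in C^\infty(\R)$ with
$$
V(q)=0\quad(q\le-1),\qquad V(q)=q^2/2\quad\text{near }q=0.
$$
For $0<\alpha\le\alpha_0$, $R_0\ge2$ and $R=R_0\alpha^{-2}$, we define
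\begin{gather}
q:=|x|-t-R,\qquad
\phi(x):=(\alpha|x|)^{-k}\chi\Bigl(\frac{\omega-\omega_0}{\alpha}\Bigr),\qquad
\psi:=V(q)\phi(x),\notag\\
w:=\tfrac12A(\partial)\bigl(A(\partial)-\partial_t\bigr)(\psi e_0).\label{w}
\end{gather}
The function $w$ is smooth. Inside $\Omega(t)$ it is supported in
$$
S(t):=\{-1\le q\le0,\ |\omega-\omega_0|\le\alpha\}.
$$
This is a piece of a spherical shell of thickness $1$ and of width comparable to
$$
\rho=\rho(t):=\alpha(t+R).
$$
With $\mu:=1/R_0$ we have
\begin{equation}\label{rho}
|S(t)|\le C\rho^{2k},\qquad \rho^{-1}\le\mu,\qquad \int_0^\infty\rho^{-2}\,dt=\mu.
\end{equation}
From here to the end of the proof of Proposition \ref{key}, the constants $C$ and $b$ do not depend on $\alpha$, $R_0$, $\ep$ or $t$.

\begin{lemma}\label{test}
On $S(t)$ we have
\begin{equation}\label{w1}
|w|+|A(\partial)w|\le C\rho^{-k},\qquad
|(\partial_t+A(\partial))w|\le C\rho^{-k-2}.
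\end{equation}
Moreover, there are $b>0$ and a number $M_\alpha\le C$ independent of $t$ such that
\begin{gather}
\Bigl|\int_{\Omega(t)}|w|^2\,dx-M_\alpha\Bigr|\le C\mu,\label{w2}\\
\int_{\Omega(t)}A(\partial)w\cdot\eta_3'(w)\,dx\ge(b-C\mu)\rho^{-k}.\label{w3}
\end{gather}
\end{lemma}

\begin{proof}
On $S(t)$ we have $(t+R)/2\le|x|\le t+R$. Hence $|\partial^\beta\phi|\le C_\beta\rho^{-k-|\beta|}$ and $|\partial^\beta\omega|\le C_\beta\rho^{-|\beta|}$ there. Since $\nabla q=\omega$ and $\partial_tq=-1$, it follows that
\begin{equation}\label{lead}
w=V''(q)\phi\,e(\omega)+O(\rho^{-k-1}),\qquad
A(\partial)w=V'''(q)\phi\,e(\omega)+O(\rho^{-k-1}).
\end{equation}
This gives the first bound in \eqref{w1}.

The function $\phi$ is homogeneous of degree $-k$, so $2\omega\cdot\nabla\phi+(n-1)\phi/|x|=0$. Therefore $(\Delta-\partial_t^2)\psi=V(q)\Delta\phi$. By (A) we have $A(\partial)^3=\Delta A(\partial)$, and so
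$$
(\partial_t+A(\partial))w
=\tfrac12A(\partial)\bigl(A(\partial)^2-\partial_t^2\bigr)(\psi e_0)
=\tfrac12A(\partial)\bigl(V(q)\Delta\phi\,e_0\bigr).
$$
This gives the second bound in \eqref{w1}.

Write $\chi_\alpha(\omega)=\chi((\omega-\omega_0)/\alpha)$ and $dx=|x|^{2k}dq\,d\omega$. By \eqref{lead} and \eqref{rho}, the estimate \eqref{w2} holds with
$$
M_\alpha=\int_{-1}^0V''(q)^2\,dq\cdot\alpha^{-2k}\int_{S^{n-1}}\chi_\alpha^2|e(\omega)|^2\,d\omega\le C.
$$
Next we use Euler's identity $e\cdot\eta_3'(e)=3\eta_3(e)$, and we replace $|x|^{-k}$ by $(t+R)^{-k}$ at the cost of a relative error $O(\rho^{-1})$. The left side of \eqref{w3} then equals
$$
\rho^{-k}\int_{-1}^03V'''(V'')^2\,dq\cdot
\alpha^{-2k}\int_{S^{n-1}}\chi_\alpha^3\,\eta_3(e(\omega))\,d\omega+O(\rho^{-k-1}).
$$
The integral in $q$ is the boundary term $V''(0)^3=1$. The factor after it is at least a positive constant $b$, because $\chi_\alpha=1$ on a cap of measure at least $c\alpha^{2k}$. This proves \eqref{w3}.
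\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
We first define the data. Since $V$ and $V'$ vanish at $-1$ and at $0$, we can approximate $V$ in $H^2(-1,0)$ by a function $V_*\in C_0^\infty(-1,0)$, to be chosen below. Put
$$
\Phi_\alpha:=\tfrac12\bigl(A(\partial)-\partial_t\bigr)\bigl(V_*(q)\phi\,e_0\bigr)\big|_{t=0},
\qquad W:=A(\partial)\Phi_\alpha.
$$
Then $\Phi_\alpha\in C_0^\infty(B_R)$. Each derivative of $\Phi_\alpha$ is supported in $S(0)$ and is $O(\rho(0)^{-k})$, with a constant depending on $V_*$ and on the order. By \eqref{rho}, $\sup_\alpha\|\Phi_\alpha\|_{H^s}<\infty$ for every $s$.

By \eqref{w}, the difference $W-w(0)$ is bounded on $S(0)$ by
$C\rho(0)^{-k}\sum_{l\le2}|(V_*-V)^{(l)}(q)|$.
Hence
\begin{equation}\label{approx}
\|W-w(0)\|_{L^2(B_R)}\le C\|V_*-V\|_{H^2(-1,0)}.
\end{equation}
We require the right side to be at most $1$. We also require $\kappa_0\le\delta$, and that $\kappa_0$ be so small that $\kappa_0|w|\le\delta_1$ on $\Omega(t)$ for all $t$. Then \eqref{hyp}, \eqref{w2} and Lemma \ref{cone} give
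\begin{equation}\label{E}
E(t)\le E(0)\le C\ep^2,
\end{equation}
with $C$ independent of $V_*$ and $\kappa_0$.

Define
$$
I(t):=\int_{\Omega(t)}d(U,\ep w)\,dx,\qquad
J(t):=\int_{\Omega(t)}w\cdot U\,dx.
$$
The function $I$ is continuous, and it is nonnegative by \eqref{d1}. Since $U(t)$ is supported in $\Omega(t)$,
$$
I(t)=E(t)-\ep J(t)+\frac{\ep^2}2\int_{\Omega(t)}|w|^2\,dx+(4C_1+1)\ep^3\int_{\Omega(t)}|w|^3\,dx.
$$
The last integral is at most $C\rho^{-k}\le C$. By \eqref{E} and \eqref{w2},
\begin{equation}\label{I}
I(t)\le I(0)-\ep\bigl(J(t)-J(0)\bigr)+C_2(\mu+\ep)\ep^2.
\end{equation}
By \eqref{d2} and \eqref{hyp},
\begin{equation}\label{I0}
I(0)\le\bigl(\kappa_0+\|W-w(0)\|_{L^2(B_R)}\bigr)^2\ep^2+C_2\ep^3.
\end{equation}

Now we test \eqref{sys} with $w$. This is allowed because $w$ is smooth and both $U$ and $\eta'(U)$ vanish outside the cone. As the $A_j$ are symmetric, $J$ is of class $C^1$ and
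\begin{align*}
J'(t)&=\int_{\Omega(t)}(\partial_t+A(\partial))w\cdot U\,dx
+\ep^2\int_{\Omega(t)}A(\partial)w\cdot\eta_3'(w)\,dx\\
&\quad+\int_{\Omega(t)}A(\partial)w\cdot\bigl(\mathcal N(U)-\eta_3'(\ep w)\bigr)\,dx
=:K_1+K_2+K_3.
\end{align*}
By \eqref{coer} we have $|U|\le C(\eta^{1/2}+\eta)$. So \eqref{w1}, \eqref{rho} and \eqref{E} give
$$
|K_1|\le C\rho^{-k-2}\bigl(|S(t)|^{1/2}E(t)^{1/2}+E(t)\bigr)\le C\ep\rho^{-2}.
$$
The term $K_2$ is bounded below by \eqref{w3}. For $K_3$, we use \eqref{w1}, \eqref{d1}, the Schwarz inequality and \eqref{w2}, and obtain
$$
|K_3|\le C\rho^{-k}\bigl(I(t)+\ep I(t)^{1/2}\bigr).
$$
After enlarging $C_2$, we arrive at
\begin{equation}\label{J}
J'(t)\ge\rho^{-k}\Bigl((b-C_2\mu)\ep^2-C_2\bigl(I+\ep I^{1/2}\bigr)\Bigr)-C_2\ep\rho^{-2}.
\end{equation}
Neither $b$ nor $C_2$ depends on $V_*$, $R_0$, $\kappa_0$, $\alpha$ or $\ep$.

We choose the remaining parameters in the following order.
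\begin{enumerate}
\item Take $\theta\in(0,1)$ with $2C_2\theta\le b/4$.
\item Take $V_*$ so that the right side of \eqref{approx} is at most $\theta/8$.
\item Take $R_0=1/\mu$ so large that $C_2\mu\le\min\{b/4,\theta^2/8\}$.
\item Decrease $\kappa_0$ so that $\kappa_0\le\theta/8$ and $C_2\kappa_0\le\theta^2/16$.
\end{enumerate}
Then \eqref{I0} gives $I(0)\le\theta^2\ep^2/8$.

Suppose that $I\le\theta^2\ep^2$ on $[0,\tau]$ for some $\tau<T$. On this interval \eqref{J} gives
$$
J'\ge\tfrac b2\ep^2\rho^{-k}-C_2\ep\rho^{-2}.
$$
We integrate this with the help of \eqref{rho} and insert the result in \eqref{I}. This yields
\begin{equation}\label{final}
\begin{split}
I(\tau)&\le I(0)+C_2(2\mu+\ep)\ep^2-\frac b2\ep^3\int_0^\tau\rho^{-k}\,dt\\
&\le\frac{\theta^2}2\ep^2-\frac b2\ep^3\int_0^\tau\rho^{-k}\,dt.
\end{split}
\end{equation}
In particular $I(\tau)<\theta^2\ep^2$. By continuity, $I\le\theta^2\ep^2$ on all of $[0,T)$, and so \eqref{final} holds for every $\tau<T$. Since $I(\tau)\ge0$, we obtain \eqref{concl} with $C_0=\theta^2/b$.
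\end{proof}

We return to Theorem \ref{main}. Write $\Phi_\alpha=(\Phi^0,\Phi^1,\dots,\Phi^n)$ with $\R^N$-valued components. By \eqref{Awave},
\begin{equation}\label{fg}
A(\partial)\Phi_\alpha=(g^\alpha,\nabla f^\alpha),\qquad
f^\alpha:=-\Phi^0,\quad g^\alpha:=-\sum_{j=1}^n\partial_j\Phi^j.
\end{equation}
Take $\alpha=\alpha_0$, $R=R_0\alpha_0^{-2}$ and $(f_0,g_0)=(f^{\alpha_0},g^{\alpha_0})$. Let $f$, $g$ and $\ep$ be as in the theorem, and let $u$ be a solution on $[0,T)$. Then $U=\Lambda(\partial u)$ is a continuous solution of \eqref{sys} and \eqref{ent}, and
\begin{equation}\label{U0}
|U(0)-\ep(g,\nabla f)|\le C\ep^2|(g,\nabla f)|^2.
\end{equation}
Hence $U(0)$ is supported in $B_R$, and
$$
\|U(0)\|_{L^\infty}\le C\kappa,\qquad
\|U(0)-\ep A(\partial)\Phi_{\alpha_0}\|_{L^2}\le C\kappa\ep.
$$
If $\kappa$ is small enough, \eqref{hyp} holds, and Proposition \ref{key} gives
$$
\ep\int_0^T(t+R)^{-(n-1)/2}\,dt\le C.
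$$
This means $T\le C\ep^{-2}$ for $n=2$ and $T\le e^{C/\ep}$ for $n=3$. Taking the supremum over $T$ completes the proof. \qed

\section{Proof of Theorems \ref{sob} and \ref{maxwell}}

For Theorem \ref{sob} we let the aperture $\alpha$ depend on $\ep$, so that the data are wave packets of Knapp type. With a large constant $C_3$, put
$$
R=C_3\,\ep^{-4/(5-n)},\qquad\alpha=(R_0/R)^{1/2}.
$$
For small $\ep$ we have $\alpha\le\alpha_0$. Let $(f_\ep,g_\ep)=(f^\alpha,g^\alpha)$ be given by \eqref{fg}. By Proposition \ref{key}, these functions are bounded in every $H^s$, and hence in $C^1$. By \eqref{U0}, the condition \eqref{hyp} holds for small $\ep$.

Suppose that there is a solution on $[0,R)$. On this interval $\alpha(t+R)\le2(R_0R)^{1/2}$. Since $1-k/2=(5-n)/4>0$, the estimate \eqref{concl} gives
$$
C_0\ge2^{-k}R_0^{-k/2}\,\ep R^{(5-n)/4}=2^{-k}R_0^{-k/2}\,C_3^{(5-n)/4}.
$$
This is false if $C_3$ is large. Hence the lifespan is at most $R$. \qed

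\medskip

For Theorem \ref{maxwell}, note that \eqref{Max} is the system \eqref{sys} with
$$
A(\xi)(\mathbf D,\mathbf B)=(-\xi\times\mathbf B,\ \xi\times\mathbf D).
$$
This matrix is symmetric. Its square is $|\xi|^2$ times the projection of both fields onto $\xi^\perp$, so (A) holds. Property (B) is assumed. For (C), take $\omega_0=\mathbf d\times\mathbf b/|\mathbf d|^2$. Then $\omega_0\times\mathbf d=\mathbf b$ and $-\omega_0\times\mathbf b=\mathbf d$, so one of the vectors $\pm(\mathbf d,\mathbf b)$ serves as $e_0$.

Taking the scalar product of \eqref{sys} with $\eta'(U)$, we see that every $C^1$ solution satisfies \eqref{ent} with equality. Put $(\mathbf D_0,\mathbf B_0)=A(\partial)\Phi_{\alpha_0}$. Both fields are curls, so they are divergence free. The condition \eqref{hyp} holds for small $\ep$, and \eqref{concl} with $k=1$ gives $T\le e^{C/\ep}$. \qed

\end{document}
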